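\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{informal}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
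\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Ergodic measures for degenerately forced fluids]{Ergodic Measures and Symmetry for Degenerately Forced Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 37L55, 37H15, 37L40, 35Q30, 93B05.}
\keywords{stochastic Navier--Stokes equations, degenerate noise, invariant measures, random dynamical systems, Lyapunov exponents, controllability}

\begin{abstract}
We classify the ergodic invariant measures of the two-dimensional Navier--Stokes equations on the torus, driven by white-in-time noise on finitely many Fourier modes whose frequencies are not collinear. This includes noise with a smaller period and noise with a single wavelength, for which unique ergodicity is expected to fail. At every viscosity, and apart from one explicit Gaussian measure, an ergodic measure is determined by the periods that its samples share with the noise. In particular, the number of ergodic measures is bounded in terms of the forced frequencies alone. The proof regards a stationary solution as a random equilibrium of a cocycle with a feedback on the noise, and deduces its nonlinear stability from a negative Lyapunov exponent. We also obtain approximate controllability by periodic forces from initial states that break the periodicity.
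\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This work describes the invariant probability measures of a two-dimensional fluid whose random forcing is too degenerate for unique ergodicity to be expected. On $\T^2=(\R/2\pi\Z)^2$ we consider the vorticity equation
\begin{align}\label{NS}
\begin{cases}
\dd w=(\nu\Delta w-u\cdot\nabla w)\,\dd t+\dd W,\qquad u=\nabla^\perp(-\Delta)^{-1}w,\\
w_0\in L^2_0(\T^2).
\end{cases}
\end{align}
The viscosity $\nu>0$ is arbitrary. The process $W$ is a non-degenerate Brownian motion in the span of $\cos(k\cdot x)$ and $\sin(k\cdot x)$, where $k$ runs over a finite symmetric set $\cZ\subset\Z^2\setminus\{0\}$. We write $\Lambda_0$ for the group generated by $\cZ$.

\medskip
\noindent\textbf{Motivation and main idea.}
Hairer and Mattingly \cite{HM06} proved that \eqref{NS} has a unique invariant measure if $\Lambda_0=\Z^2$ and $\cZ$ contains vectors of different lengths. When one of these conditions fails, there is a proper invariant subspace. It consists of functions with a smaller period, or it is finite dimensional and carries an Ornstein--Uhlenbeck process. The smallest such subspace supports exactly one invariant measure \cite[Theorem~2.3]{HM06}. At large viscosity there is no other \cite{Mat99}. At small viscosity further invariant measures are expected \cite[Remark~2.4]{HM06}, and one would like to know what the set of all of them can be.

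This question has been studied in finite-dimensional models. Coti Zelati and Hairer \cite{CH21} introduced a stochastic Lorenz system as a toy model for it. They showed that there are never more than two ergodic measures, and that there are exactly two when the noise is strong. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP25} obtained exactly two for a degenerately forced Lorenz~96 system with weak damping. Hairer and Stacy \cite{HS26} established transitions to non-uniqueness for several models, among them truncations of \eqref{NS}. A count of this kind has two independent parts. One constructs additional measures, and the other proves that there are no more. We settle the second part for the full equation \eqref{NS} and every non-collinear $\cZ$. We are not aware of an earlier proof that the number of ergodic measures is finite in this setting.

In finite dimensions the second part follows from H\"ormander's theorem and controllability away from the invariant subspace. For \eqref{NS}, the usual substitute for H\"ormander's theorem is the asymptotic strong Feller property, obtained from moment bounds on the Malliavin matrix \cite{HM06,HM11}. In our situation this matrix degenerates on the invariant subspaces. These subspaces cannot be avoided, because the origin belongs to the support of every invariant measure. Moreover, no constant vector field transverse to them is available, so the familiar spreading of the noise from mode to mode does not reach the remaining directions.

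Our way around the first difficulty includes a stability step that parallels the work of Ghani Varzaneh \cite{GV26} on singular SPDEs, which builds on \cite{GVR23}. There the equation is viewed as a cocycle over an ergodic base and is linearized at a random stationary point. A negative Lyapunov exponent and a \emph{first-order approximation condition} then give nonlinear exponential stability. Like this scheme, our argument only needs \emph{logarithms} of pathwise bounds to be integrable. We take as stationary point a trajectory distributed according to an unknown ergodic measure. Its top exponent may well be positive, so we modify the cocycle by a feedback acting on the noise. Any event of positive probability on which the Malliavin derivative has dense range is enough to make the exponent of the modified cocycle negative. No information is needed near the invariant subspaces.

The second difficulty is algebraic. A large force in a single mode makes the solution follow the Euler equation linearized at that mode. Commutators of these linear flows are compact diagonal operators. By moving one end of a Fourier interaction to infinity, we use these operators to isolate rotations of \emph{individual} Fourier modes. This gives both the dense range and the controllability that we need.

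Several of our tools are taken from earlier work. The regularized least-squares feedback is that of \cite{HM06}, and its use as a transformation of the noise follows Kuksin, Nersesyan and Shirikyan \cite{KNS20}. Contraction on only a positive fraction of a stationary trajectory was used by Lian, Liu and Lu \cite{LLL26} for the projective process of \eqref{NS} with non-degenerate noise; see also Punshon-Smith and Rosati \cite{PR26} for that problem. The quadratic variation argument goes back to Mattingly and Pardoux \cite{MP06}. The large-control limits belong to the method of Agrachev and Sarychev \cite{AS05}, in the form developed in \cite{GHM18}. The diagonal commutators were introduced by Bedrossian and Punshon-Smith \cite{BP24}, who analysed them for Galerkin truncations with computer assistance.

\medskip
\noindent\textbf{Main contributions.}
\begin{enumerate}
\item We classify the ergodic measures in Theorem~\ref{main}. Informally, the result reads as follows.
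\begin{informal}
Let $\cZ$ be non-collinear and let $\nu>0$. For each lattice $\Lambda$ between $\Lambda_0$ and $\Z^2$, there is at most one ergodic invariant measure for which the forced frequencies and those of a typical sample generate $\Lambda$. When all forced frequencies have the same length, the Gaussian invariant measure is counted separately.
\end{informal}
For instance, there are at most two ergodic measures if $\cZ$ has two lengths and $\Lambda_0$ has prime index, or if $\cZ$ has one length and generates $\Z^2$. This extends the upper bounds of \cite{CH21,BBP25} to the equation that motivated them.

\item If $\cZ$ has two lengths, the only obstruction to approximate controllability is a period shared by the initial state and the forces; see Theorem~\ref{control}. The controls need not generate $\Z^2$, as they do in the saturation argument of \cite{AS05}.

\item We describe which measure the time averages select in Theorem~\ref{select}. In particular, in the two examples above they converge almost surely from every initial condition. We also show that a spatially homogeneous noise admits only spatially homogeneous invariant measures; see Corollary~\ref{homog}.
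\end{enumerate}

We do not decide which lattices actually carry a measure, which depends on $\nu$. Collinear forcing has additional symmetries and is not treated; see Remark~\ref{collinear}.

\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{pre} fixes the notation and lists standard facts. Section~\ref{det} is deterministic, and its main results are Proposition~\ref{algebra} and Theorem~\ref{control}. In Section~\ref{prob} we prove that the Malliavin derivative has dense range, construct the feedback cocycle and establish its stability. Section~\ref{res} contains the classification and its consequences. The proof of Proposition~\ref{algebra} is given in Appendix~\ref{app}.

\section{Preliminaries}\label{pre}

\subsection{Notations}
\begin{itemize}
\item $H=L^2_0(\T^2)$ is the space of real functions with mean zero. Its norm $\|\cdot\|$ is normalized so that the functions $e_\ell=e^{i\ell\cdot x}$ are orthonormal in the complexification. We write $w=\sum_{\ell\ne0}\hat w(\ell)e_\ell$, and call $\ell$ a \emph{frequency of $w$} if $\hat w(\ell)\neq0$. The Sobolev spaces are $H^s$, and $H^\infty=\bigcap_sH^s$.

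\item We set $A=-\Delta$, $\nabla^\perp=(\partial_2,-\partial_1)$, and
\[
B(f,g)=(\nabla^\perp A^{-1}f)\cdot\nabla g,\qquad L_fv=B(f,v)+B(v,f),\qquad N(w)=-\nu Aw-B(w,w).
\]
With $k\times\ell=k_1\ell_2-k_2\ell_1$ and $L_k:=L_{e_k}$, one has
\begin{align}\label{ck}
L_ke_\ell=c_k(\ell)e_{\ell+k},\qquad c_k(\ell)=(k\times\ell)\rho_k(\ell),\qquad \rho_k(\ell)=\frac1{|k|^2}-\frac1{|\ell|^2}.
\end{align}
A \emph{real mode} of frequency $k$ is a real multiple of $\cos(k\cdot x)$ or of $\sin(k\cdot x)$.

\item $F$ is the span of the real modes with frequency in $\cZ$. We assume throughout that $\cZ$ is not contained in a line. A \emph{lattice} is a group $\Lambda$ with $\Lambda_0\subseteq\Lambda\subseteq\Z^2$, so there are finitely many lattices. The space $H_\Lambda$ consists of the $w\in H$ with all frequencies in $\Lambda$, and $\Lambda(w)$ is the smallest lattice with $w\in H_{\Lambda(w)}$.

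\item We distinguish two cases.
\begin{itemize}
\item[\textbf{I.}] $\cZ$ contains vectors of different lengths. The elements of $\Lambda_0\setminus\{0\}$ are called \emph{passive}, and we set $\cK=\Lambda_0\setminus\{0\}$.
\item[\textbf{II.}] All elements of $\cZ$ have length $K$. The vectors of length $K$ in $\Z^2$ are called \emph{passive}, and we set $\cK=\cZ$ and $\rho(\ell)=K^{-2}-|\ell|^{-2}$. We write $H_{\mathrm{sh}}$ for the span of the real modes of passive frequency.
\end{itemize}
All other non-zero frequencies are \emph{active}.

\item A \emph{sector} is the set of active frequencies in a coset of $\Lambda_0$, provided that this set is not empty. Thus every coset contains a sector, except for $\Lambda_0$ itself in Case~I. A sector is \emph{populated} by $w$ if it contains a frequency of $w$. A vector $w\in H_\Lambda$ is \emph{full} if it populates every sector contained in $\Lambda$.

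\item The \emph{class} of $\Lambda$ is
\[
\cO_\Lambda=\{w:\Lambda(w)=\Lambda\}\ \text{ in Case I},\qquad
\cO_\Lambda=\{w:\Lambda(w)=\Lambda\}\setminus H_{\mathrm{sh}}\ \text{ in Case II}.
\]
Both $\cO_\Lambda$ and the set of full vectors are open in $H_\Lambda$.

\item For $T>0$, $\Omega_T$ is the space of continuous paths $\eta:[0,T]\to F$ with $\eta_0=0$, equipped with the uniform norm. The law of $W$ on it is $\gamma$, with Cameron--Martin space $\cH$. For $x\in H$ and $\eta\in\Omega_T$, $S_t(x,\eta)$ denotes the solution of
\[
w_t=x+\int_0^tN(w_s)\,\dd s+\eta_t .
\]

\item $\P_x$ is the law of the solution of \eqref{NS} started at $x$, and $P_t$ is the Markov semigroup. For a probability measure $\mu$ on $H$, $\fB_\mu$ is the event that $\frac1t\int_0^t\delta_{w_s}\,\dd s$ converges weakly to $\mu$ as $t\to\infty$.
\end{itemize}

\subsection{Ingredients}
The analytic facts below are standard; see \cite[Chapter~2]{KS12} and \cite{MP06}.
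\begin{itemize}
\item The map $S:H\times\Omega_T\to C([0,T];H)$ is smooth, and $S$ and its derivatives are bounded on bounded sets. The operator $D_xS_T$ is compact, and $w-\eta\in C^1((0,T];H^\infty)$. In particular, $P_t$ is Feller.

\item Every invariant measure $\mu$ satisfies $\int\|x\|^4\mu(\dd x)<\infty$. For every initial condition, $\frac1t\int_0^t\|\nabla w_s\|^2\dd s$ is almost surely bounded as $t\to\infty$.

\item Since $\|B(w,w)\|_{H^{-3/2}}\le C\|w\|^2$, the mild formulation gives
\begin{align}\label{short}
\|S_t(x,\eta)-e^{-\nu tA}x-\eta_t\|\le C_M\,t^{1/4}\qquad\text{for }\|x\|,\|\eta\|_\infty\le M,\quad t\le1.
\end{align}

\item If $f$ is a real mode, then $B(f,f)=0$, and $L_f$ is a divergence-free transport operator plus an operator that is bounded on every $H^s$. It therefore generates a strongly continuous group on every $H^s$, with norm at most $e^{C_s|t|}$ at time $t$.

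\item Each $H_\Lambda$ is invariant under \eqref{NS}. In Case~II, $B(w,w)=0$ on $H_{\mathrm{sh}}$. Hence $H_{\mathrm{sh}}$ is invariant too, and it supports a unique invariant measure $\mu_{\mathrm G}$, which is Gaussian. An invariant subspace has measure zero or one under an ergodic measure. Consequently:
\begin{align}\label{classes}
\text{every ergodic measure other than $\mu_{\mathrm G}$ is carried by one class $\cO_\Lambda$.}
\end{align}

\item If a measure-preserving flow on a standard probability space is ergodic, then so is its time-$T$ map for all $T$ outside a countable set \cite{PS71}. Hence an ergodic invariant measure of \eqref{NS} is ergodic for $P_T$, for some $T>0$.
\end{itemize}

\section{The controlled equation}\label{det}

In this section $\eta$ is a deterministic control.

\begin{assumption}\label{fixL}
In Sections~\ref{det} and~\ref{prob} and in Appendix~\ref{app}, a lattice $\Lambda$ is fixed. All functions, operators and open sets are taken in $H_\Lambda$, and all frequencies, cosets and sectors lie in $\Lambda$.
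\end{assumption}

\subsection{Linearization}
We write
\[
J=D_xS_T(x,\eta),\qquad \cA=D_\eta S_T(x,\eta)|_{\cH},\qquad I(x,\eta)=\int_0^T\|S_t(x,\eta)\|^4\dd t .
\]
The following estimates will give the first-order approximation condition.

\begin{lemma}\label{first}
There is a constant $C$ such that, for $v\in H_\Lambda$, $\zeta\in\cH$ and $r=\|v\|+\|\zeta\|_\cH$,
\begin{align*}
\|Jv+\cA\zeta\|+\sup_{t\le T}\|S_t(x+v,\eta+\zeta)-S_t(x,\eta)\|&\le Ce^{CI(x,\eta)}r,\\
\|S_T(x+v,\eta+\zeta)-S_T(x,\eta)-Jv-\cA\zeta\|&\le Ce^{CI(x,\eta)}r^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $w=S(x,\eta)$. The difference $d$ of the two solutions satisfies
\[
\partial_td=-\nu Ad-L_wd-B(d,d)+\dot\zeta,\qquad d_0=v.
\]
For any $g$ we have $\langle B(g,g),g\rangle=0$ and $\|\nabla^\perp A^{-1}g\|_\infty\le C\|g\|^{1/2}\|\nabla g\|^{1/2}$. It follows that
\[
|\langle L_wg,g\rangle|=|\langle B(g,g),w\rangle|\le\tfrac\nu4\|\nabla g\|^2+C\|w\|^4\|g\|^2 .
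\]
Gr\"onwall's inequality gives $\sup_t\|d\|^2+\int_0^T\|\nabla d\|^2\dd t\le Ce^{CI}r^2$. The same bound holds for the solution of the linearized equation, in which $B(d,d)$ is omitted. The difference of the two solves the linearized equation with zero initial value and source $-B(d,d)$. Since $\|B(d,d)\|_{H^{-1}}\le C\|d\|\|\nabla d\|$, the same energy estimate gives the second claim.
\end{proof}

\subsection{A Lie algebra of weighted shifts}
We first record how frequencies are connected. For $k\in\cZ$, we call $a$ and $a+k$ \emph{neighbours} if $k\times a\ne0$ and neither of them has length $|k|$. This relation is symmetric, and it implies $c_k(a)\neq0$.

\begin{lemma}\label{graph}
\begin{enumerate}
\item Any two points of sufficiently large norm in the same coset of $\Lambda_0$ are joined by a chain of neighbours.
\item In Case~II, any two points of a sector are joined by such a chain.
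\item In Case~I, let $\cZ'\supseteq\cZ$ be a set that contains $\ell+k$ whenever $\ell\in\cZ'$, $k\in\cZ$ and $c_k(\ell)\ne0$. Then $\cZ'\supseteq\Lambda_0\setminus\{0\}$.
\end{enumerate}
\end{lemma}

The last item is due to \cite{HM06}; we include its short proof.

\begin{proof}
(1) Since $\Lambda_0$ has rank two, two far points of a coset are joined by a path with steps in $\cZ$ that avoids a prescribed disc. Suppose that a step from $a$ to $a+k$ has $k\times a=0$. Choose $k'\in\cZ$ not parallel to $k$, and replace the step by the chain $a$, $a+k'$, $a+k'+k$, $a+k$.

(2) Let $a$ be active and choose $k\in\cZ$ not parallel to $a$. The line $a+\R k$ meets the closed disc of radius $K$ in a segment of length less than $2K=2|k|$, if at all. So at most two points of $a+\Z k$ lie in this disc, and they are consecutive. Hence one of the rays $\{a\pm jk:j\ge1\}$ avoids the disc. This joins $a$ to far points, and (1) applies.

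(3) There are non-parallel $k,k'\in\cZ$ with $|k|\ne|k'|$ and $k\cdot k'\ge0$. Then $k'+jk\in\cZ'$ for all $j\geq0$. By (1), $\cZ'$ contains all far points of $\Lambda_0$. Given $m\in\Lambda_0\setminus\{0\}$, choose $k\in\cZ$ not parallel to $m$ with $k\cdot m\ge0$. Then $c_{-k}(m+jk)\ne0$ for all $j\ge1$, so we can descend from a far point to $m$.
\end{proof}

A \emph{shift} with step $p\in\Lambda_0$ and weight $z$ is an operator $e_\ell\mapsto z(\ell)e_{\ell+p}$, where $z(-p)=0$. The conjugate of an operator $Z$ is $\bar Zv=\overline{Z\bar v}$, and $Z$ is \emph{real} if $\bar Z=Z$. Let $\cW$ be the space of real operators that are finite sums of shifts with bounded weights. These operators are bounded on every $H^s$.

We write $E_{b,a}$ for the operator that maps $e_a$ to $e_b$ and annihilates the other exponentials. Thus $\bar E_{b,a}=E_{-b,-a}$. We set
\[
R_a=E_{a,a}-E_{-a,-a},\qquad\text{and, in Case II,}\qquad Z_{b,a}=\rho(a)E_{b,a}-\rho(b)E_{-a,-b}.
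\]
The real operator $iR_a$ generates the rotation of the phase of $\hat w(a)$.

\begin{definition}\label{adm}
A real Lie algebra $\fb\subseteq\cW$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $[L_{\cos(k\cdot x)},L_{\sin(k\cdot x)}]\in\fb$ for every $k\in\cK$.
\item[(A2)] $[L_f,Z]\in\fb$ if $f$ is a real mode with frequency in $\cK$ and $Z\in\fb$ has weights of order $O(|\ell|^{-1})$.
\item[(A3)] If $Z_n\in\fb$ converges to $Z\in\cW$ strongly on every $H^s$, then $Z\in\fb$.
\end{enumerate}
We write $\fb_\C=\fb+i\fb$.
\end{definition}

The operators in (A2) belong to $\cW$ because $c_k(\ell)=O(|\ell|)$. For (A1) this follows from \eqref{hk} below.

\begin{proposition}\label{algebra}
Let $\fb$ be admissible.
\begin{enumerate}
\item In Case~I, $\fb_\C$ contains $E_{b,a}$ for all $a,b$ in a common sector.
\item In Case~II, $\fb_\C$ contains $Z_{b,a}$ for all $a,b$ in a common sector. It also contains $E_{m,a}$ whenever $m$ is passive, $a$ is active and $m-a\in\Lambda_0$.
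\end{enumerate}
In particular, in both cases $iR_a\in\fb$ for every active $a$.
\end{proposition}

\begin{proof}
The proof is given in Appendix~\ref{app}.
\end{proof}

\subsection{Control invariant sets}
A closed set $\cC\subseteq H_\Lambda$ is \emph{control invariant} if $S_t(x,\eta)\in\cC$ for all $x\in\cC$, all $t\ge0$ and all controls $\eta$. The closure of the set reachable from a point is control invariant. So is the support of an invariant measure carried by $H_\Lambda$, because $S$ is continuous and $\gamma$ has full support.

\begin{lemma}\label{moves}
Let $\cC$ be control invariant.
\begin{enumerate}
\item $\cC$ is weakly sequentially closed.
\item For every real mode $f$ with frequency in $\cK$, we have $\cC+f\subseteq\cC$ and $e^{sL_f}\cC\subseteq\cC$ for all $s\in\R$.
\item The set $\fb=\{Z\in\cW:e^{tZ}\cC\subseteq\cC\text{ for all }t\in\R\}$ is an admissible Lie algebra.
\end{enumerate}
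\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $x_n\in\cC$ converge weakly to $x$. Then $e^{-\nu tA}x_n\to e^{-\nu tA}x$ in norm. By \eqref{short}, $e^{-\nu tA}x$ lies within distance $Ct^{1/4}$ of $\cC$. Letting $t\to0$ proves (1).

\textbf{Step 2.} Let $V=\{g:\cC+\R g\subseteq\cC\}$, which is a closed linear space. Applying \eqref{short} with $\eta_s=sf/t$ and letting $t\to0$ shows that $F\subseteq V$.

Let $f\in V$ be a real mode of frequency $k$, let $x\in\cC$, and put $\theta(s)=e^{-\nu|k|^2\delta s}$ for $\delta>0$. The function $v(s)=S_{\delta s}(x+\delta^{-1}f,0)-\delta^{-1}\theta(s)f$ takes values in $\cC$ and solves
\[
\partial_sv=-\theta L_fv-\delta\big(\nu Av+B(v,v)\big),\qquad v(0)=x.
\]
For smooth $\tilde x$, put $\tilde v(s)=e^{-sL_f}\tilde x$ and $z=v-\tilde v$. We have $\langle B(v,v),z\rangle=\langle B(v,\tilde v),z\rangle$ and $|\langle L_fz,z\rangle|\le C\|z\|^2$. On bounded intervals of $s$ this gives
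\[
\partial_s\|z\|\le(C+\delta C_{\tilde x})\|z\|+\delta C_{\tilde x},
\]
where $C$ does not depend on $\tilde x$. Letting $\delta\to0$ and then $\tilde x\to x$, we obtain $e^{-sL_f}x\in\cC$. Replacing $f$ by $-f$ gives the other sign of $s$.

If in addition $g\in V$ is smooth, then
\[
\cC\ni e^{(s/n)L_f}(x+ng)-ng\longrightarrow x+sL_fg\qquad(n\to\infty),
\]
so $L_fg\in V$. In Case~I, \eqref{ck} and Lemma~\ref{graph}(3) now show that $V$ contains every real mode with frequency in $\cK$. In Case~II this holds because $\cK=\cZ$. This proves (2).

\textbf{Step 3.} The set $\fb$ is a linear space by the Lie product formula. It satisfies (A3), because strong convergence of bounded operators implies strong convergence of their exponentials.

Let each of $X$ and $Y$ be either an element of $\fb$ or an operator $L_f$ as in (2), and suppose that $[X,Y]\in\cW$. On $H^\infty$, Duhamel's formula gives
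\[
e^{sX}e^{sY}-e^{sY}e^{sX}=\int_0^s\!\!\int_0^se^{(s-b)Y}e^{aX}[X,Y]e^{(s-a)X}e^{bY}\,\dd a\,\dd b .
\]
Hence $e^{sX}e^{sY}e^{-sX}e^{-sY}=1+s^2Z_s$, where $Z_s$ is bounded on $H$ uniformly for small $s$ and converges strongly to $[X,Y]$ as $s\to0$. For $t\geq0$, the operators $(1+s^2Z_s)^{\lfloor t/s^2\rfloor}$ preserve $\cC$ and converge strongly to $e^{t[X,Y]}$. Exchanging $X$ and $Y$ covers $t<0$. Thus $[X,Y]\in\fb$, which shows that $\fb$ is a Lie algebra satisfying (A1) and (A2).
\end{proof}

The operators of Proposition~\ref{algebra} preserve cosets. To populate new sectors we have to use the nonlinearity.

\begin{lemma}\label{populate}
A control invariant set $\cC$ that meets $\cO_\Lambda$ contains a full vector.
\end{lemma}

\begin{proof}
In Case~I with $\Lambda=\Lambda_0$ there are no sectors, and nothing has to be proved. Otherwise, choose $y\in\cC\cap\cO_\Lambda$ with the largest possible number of populated sectors. This number is positive. By maximality, every point of $\cC$ close to $y$ populates exactly the same sectors.

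Let $\kappa$ be a populated sector and let $b$ be any frequency of $y$. Suppose that the coset of $\kappa+b$ contains a sector $\kappa'$ that is not populated. Choose $a\in\kappa$ of large norm, not parallel to $b$, such that $c_a(b)\ne0$ and $a+b\in\kappa'$. By Lemma~\ref{moves} and Proposition~\ref{algebra}, there is $Z\in\fb$ with $\widehat{Zy}(a)\ne0$. Replacing $y$ by $e^{sZ}y$ with $s$ small, we may therefore assume that $\hat y(a)\hat y(b)\ne0$.

The vectors $y^\vartheta=e^{i\vartheta R_a}y$ belong to $\cC$ and have the same frequencies as $y$. The Fourier coefficient of $B(y^\vartheta,y^\vartheta)$ at $a+b$ has the form
\[
c_a(b)\hat y(a)\hat y(b)\,e^{i\vartheta}+\alpha+\beta e^{-i\vartheta},
\]
with $\alpha,\beta$ independent of $\vartheta$. So it is non-zero for some $\vartheta$. For small $t>0$, the point $S_t(y^\vartheta,0)\in\cC\cap\cO_\Lambda$ then populates $\kappa'$, as well as all sectors populated by $y$. This contradicts maximality.

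Consider the set of cosets that contain a populated sector, and add $\Lambda_0$ to it in Case~I. We have shown that this non-empty set is stable under the addition of every frequency of $y$. These frequencies generate the finite group $\Lambda/\Lambda_0$. Hence the set is the whole group, and $y$ is full.
\end{proof}

In Case~II, we associate with a sector $\kappa$ the quadratic form
\[
q_\kappa(w)=\sum_{\ell\in\kappa\cup(-\kappa)}\rho(\ell)|\hat w(\ell)|^2 .
\]
It is preserved by the linear flows above, so it restricts the possible moves.

\begin{theorem}[Controllability]\label{control}
Let $\cC\subseteq H_\Lambda$ be control invariant and suppose that it meets $\cO_\Lambda$.
\begin{enumerate}
\item In Case~I, $\cC=H_\Lambda$. In particular, the set reachable from any $x\in H$ is dense in $H_{\Lambda(x)}$.
\item In Case~II, there is a full vector $y$ such that $\cC$ contains the open set
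\[
U(y)=\{z\text{ full}:q_\kappa(z)<q_\kappa(y)\text{ for every sector }\kappa\}.
\]
\end{enumerate}
In both cases, any two such sets $\cC$ contain a common non-empty open set of full vectors.
\end{theorem}

\begin{proof}
Let $\fb$ be the Lie algebra of Lemma~\ref{moves}, and let $y\in\cC$ be full. Write $\Pi_\ell=E_{\ell,\ell}+E_{-\ell,-\ell}$.

\textbf{Step 1.} Consider Case~I. By Lemma~\ref{moves}(2), $\cC+H_{\Lambda_0}\subseteq\cC$. For active $\ell$ we have $\Pi_\ell\in\fb$, so $\cC$ is preserved by $1-\Pi_\ell=\lim_{s\to\infty}e^{-s\Pi_\ell}$. Since $\cC$ is closed, we may assume that $y$ is a trigonometric polynomial.

Take a finite symmetric set of frequencies in $\kappa\cup(-\kappa)$. On the corresponding real space, $\fb$ contains $\mathfrak{gl}_n(\C)$ if $\kappa\ne-\kappa$, and $\mathfrak{gl}_{2n}(\R)$ if $\kappa=-\kappa$. The associated connected groups act transitively on non-zero vectors, and they fix all other modes. Therefore $\cC$ contains every full trigonometric polynomial, and (1) follows.

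\textbf{Step 2.} Consider Case~II. Let $\ell$ and $m\ne\pm\ell$ lie in the same sector, with $|\ell|,|m|>K$. On the span of $e_\ell$ and $e_m$, the operator $Z_{m,\ell}+\bar Z_{m,\ell}\in\fb$ acts by
\[
e_\ell\mapsto\rho(\ell)e_m,\qquad e_m\mapsto-\rho(m)e_\ell .
\]
Its flow at time $\frac\pi2(\rho(\ell)\rho(m))^{-1/2}$ is an operator $g_m$ that exchanges the two modes, up to factors that stay bounded as $|m|\to\infty$. For every $x$, $g_mx$ converges weakly to $(1-\Pi_\ell)x$. By Lemma~\ref{moves}(1), $1-\Pi_\ell$ preserves $\cC$. So we may again assume that $y$ is a full trigonometric polynomial.

Take a finite symmetric set of frequencies in $\kappa\cup(-\kappa)$. On the corresponding space, the operators $Z_{b,a}$ span the complexified Lie algebra of coset-preserving isometries of $q_\kappa$. The associated connected group is $U(p,p')$ if $\kappa\ne-\kappa$, and $SO_0(2p,2p')$ if $\kappa=-\kappa$. In either case it is transitive on each set $\{v\ne0:q_\kappa(v)=c\}$. Indeed, the isometry group is transitive by Witt's theorem, and the set is connected because neither real index of $q_\kappa$ equals one.

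The passive coefficients of a full vector $x\in\cC$ can be changed at will. Given a passive $m$, choose an active $a\in m+\Lambda_0$ with $\hat x(a)\ne0$. For $\alpha\in\C$, the exponential of $\alpha E_{m,a}+\bar\alpha E_{-m,-a}\in\fb$ adds $\alpha\hat x(a)$ to $\hat x(m)$ and changes no other pair of coefficients. Thus $\cC$ contains every full trigonometric polynomial at which all the forms $q_\kappa$ take the same values as at $y$.

Now let $z\in U(y)$ be a trigonometric polynomial. For each pair $\pm\kappa$, add to $z$ a real mode of large frequency in $\kappa$, with the amplitude that raises $q_\kappa(z)$ to $q_\kappa(y)$. The result belongs to $\cC$. As these frequencies tend to infinity, the amplitudes remain bounded and the result converges weakly to $z$. Hence $z\in\cC$, and (2) follows by density.

\textbf{Step 3.} It remains to see that $U(y)\cap U(y')\neq\emptyset$ for full $y,y'$. If $\kappa$ contains a frequency shorter than $K$, then $q_\kappa$ takes arbitrarily negative values. If it does not, then $q_\kappa(y)$ and $q_\kappa(y')$ are positive, and any small non-zero component in $\kappa\cup(-\kappa)$ will do. The components in the finitely many pairs $\pm\kappa$ can be chosen independently.
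\end{proof}

\section{Probabilistic preparations}\label{prob}

We now prove that an ergodic measure which charges the full vectors attracts the trajectories that start near its typical points.

\subsection{The range of the Malliavin derivative}
The first lemma is the pathwise argument of \cite{MP06}.

\begin{lemma}\label{wiener}
For $\gamma$-almost every $\eta$ the following holds. Let $\Phi(t,z)$ be a polynomial in $z\in F$ whose coefficients are $C^1$ functions of $t\in(0,T)$. If $\Phi(t,\eta_t)=0$ for all $t$, then $\Phi\equiv0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the covariance of $W_1$. Almost every $\eta$ has quadratic covariation $t\Sigma$ along the dyadic partitions. For such $\eta$, Taylor's formula shows that the quadratic variation of $t\mapsto\Phi(t,\eta_t)$ on a compact subinterval is the integral of $\nabla_z\Phi\cdot\Sigma\nabla_z\Phi$ along $(t,\eta_t)$. Since $\Sigma$ is positive definite, $\nabla_z\Phi(t,\eta_t)=0$ for all $t$. By iteration, all $z$-derivatives of $\Phi(t,\cdot)$ vanish at $\eta_t$.
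\end{proof}

\begin{proposition}\label{dense}
Let $\eta$ be as in Lemma~\ref{wiener} and let $x\in H_\Lambda$. If $S_T(x,\eta)$ is full, then $\cA:\cH\to H_\Lambda$ has dense range.
\end{proposition}

\begin{proof}
Let $w_t=S_t(x,\eta)$, and let $\varphi_T\in H_\Lambda$ be orthogonal to the range of $\cA$. Solve $\dot\varphi_t=-DN(w_t)^*\varphi_t$ backwards in time. The solution is continuous on $(0,T]$ and continuously differentiable on $(0,T)$. Since $\langle\varphi_T,\cA\zeta\rangle=\int_0^T\langle\varphi_t,\dot\zeta_t\rangle\dd t$, we have $\varphi_t\perp F$ for all $t\in(0,T)$.

\textbf{Step 1.} We consider continuous polynomial vector fields on $H_\Lambda\cap H^\infty$, with the bracket $[X,Y]=DY\,X-DX\,Y$. For linear fields this is the operator commutator up to sign. Set
\[
\fM=\{P:\langle\varphi_t,P(w_t)\rangle=0\text{ for all }t\in(0,T)\},\qquad \fN=\{X:[X,\fM]\subseteq\fM\},\qquad \fJ=\fM\cap\fN .
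\]
By the Jacobi identity, $\fN$ is a Lie algebra, and $\fJ$ is an ideal in it.

For $P\in\fM$, Lemma~\ref{wiener} applies to $\Phi(t,z)=\langle\varphi_t,P(w_t-\eta_t+z)\rangle$, so $\Phi\equiv0$. Differentiate in $z$, or in $t$, and then put $z=\eta_t$. This gives $[f,P]\in\fM$ for every constant field $f\in F$, and $[N,P]\in\fM$. Thus $F\subseteq\fJ$ and $N\in\fN$.

If a real mode $f$ belongs to $\fJ$, then so does $[f,N]=-\nu Af-L_f$, and hence so does the linear field $L_f$. For constant $g$ we have $[g,L_f]=L_fg$. Using Lemma~\ref{graph}(3) in Case~I, we conclude that $\fJ$ contains $f$ and $L_f$ for every real mode $f$ with frequency in $\cK$.

If $Z_n\to Z$ as in (A3), then $Z_nw\to Zw$ and $[Z_n,P](w)\to[Z,P](w)$ for every smooth $w$ and every polynomial field $P$. It follows that $\fb=\fJ\cap\cW$ is admissible.

\textbf{Step 2.} We claim that $E_{b,a}\in\fb_\C$ for all $a,b$ in a common sector. In Case~I this is Proposition~\ref{algebra}. In Case~II, suppose first that $|a|\ne|b|$, and define
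\[
N_0=\big(1+\ad(iR_a)^2\big)\big(1+\ad(iR_b)^2\big)N\in\fN .
\]
A monomial $\hat w(j)\hat w(j')e_{j+j'}$ occurs in $B(w,w)$ only if $j$, $j'$ and $j+j'$ are pairwise non-parallel. So at most one of these frequencies equals $\pm a$. The operator $1+\ad(iR_a)^2$ annihilates the monomial if one of them does, and fixes it otherwise. It also fixes the linear field $A$.

Hence $N_0$ is the sum of $-\nu A$ and a quadratic field that involves none of the frequencies $\pm a,\pm b$. This quadratic field commutes with $Z_{b,a}$. Bracketing $N_0$ with $Z_{b,a}$ therefore shows that $\fb_\C$ contains
\[
AZ_{b,a}-Z_{b,a}A=(|b|^2-|a|^2)\big(\rho(a)E_{b,a}+\rho(b)E_{-a,-b}\big).
\]
Combining this with $Z_{b,a}$ gives $E_{b,a}\in\fb_\C$. If $|a|=|b|$, take the commutator of $E_{b,m}$ and $E_{m,a}$, where $m$ lies in the same sector and $|m|\to\infty$, and use (A3).

\textbf{Step 3.} For $t<T$ close to $T$, the vector $w_t$ is full. Given an active $b$, choose $a$ in the same sector with $\hat w_t(a)\ne0$. Then $\varphi_t$ is orthogonal to $E_{b,a}w_t=\hat w_t(a)e_b$. Passive frequencies are handled by the constant fields in Case~I, and by the operators $E_{m,a}$ of Proposition~\ref{algebra} in Case~II. Thus $\varphi_t=0$, and letting $t\to T$ gives $\varphi_T=0$.
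\end{proof}

\subsection{The feedback cocycle}
For the rest of this section we make the following assumption.

\begin{assumption}\label{mu}
The measure $\mu$ is an ergodic invariant measure carried by $H_\Lambda$, and it gives positive mass to the set of full vectors. The time $T>0$ is such that $\mu$ is ergodic for $P_T$.
\end{assumption}

The base of our cocycle is the probability space $(H_\Lambda\times\Omega_T^{\mathbb N},\,\mu\otimes\gamma^{\otimes\mathbb N})$, with the map
\[
\Theta(x,\eta^0,\eta^1,\dots)=(S_T(x,\eta^0),\eta^1,\eta^2,\dots).
\]
This map preserves the measure and is ergodic. Functions of $(x,\eta)$ are regarded as functions of $(x,\eta^0)$. By stationarity, $\E I=T\int\|x\|^4\mu(\dd x)<\infty$. Lemma~\ref{first} then gives $\E\log(1+\|J\|)<\infty$.

\begin{lemma}\label{feedback}
There exist $\varepsilon_0>0$, a finite-dimensional subspace $\cH_0\subset\cH$ and a bounded continuous map $G:H_\Lambda\times\Omega_T\to\mathcal L(H_\Lambda,\cH_0)$ with the following properties. The map $G$ is Lipschitz in $\eta$, uniformly in $x$. The function $\alpha=\varepsilon_0+\|J+\cA G\|$ has an integrable logarithm, and $\E\log\alpha<0$.
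\end{lemma}

\begin{proof}
Let $\cH_M$ be increasing finite-dimensional subspaces with dense union in $\cH$. Let $\cA_M$ be the composition of $\cA$ with the orthogonal projection onto $\cH_M$. Put $\chi_M=\min\{1,(M-\|x\|-\|\eta\|_\infty)_+\}$ and, for $\delta>0$,
\[
G=-\chi_M\,\cA_M^*(\cA_M\cA_M^*+\delta)^{-1}J .
\]
This map has the required regularity, because $\chi_M$ is Lipschitz with bounded support. Moreover,
\[
J+\cA G=(1-\chi_M)J+\chi_M\,\delta(\cA_M\cA_M^*+\delta)^{-1}J ,
\]
so $\|J+\cA G\|\le\|J\|$. Since $J$ is compact, $J+\cA G$ converges in norm to $\delta(\cA\cA^*+\delta)^{-1}J$ as $M\to\infty$. If $\cA$ has dense range, this limit tends to zero in norm as $\delta\to0$.

By Proposition~\ref{dense} and stationarity, $\cA$ has dense range on an event of probability $p>0$. Choose $\varepsilon_0\in(0,\frac12)$ such that
\[
\E\log(1+\|J\|)+\tfrac p2\log(2\varepsilon_0)<0 .
\]
Then choose $\delta$ and $M$ such that $\|J+\cA G\|\le\varepsilon_0$ with probability at least $p/2$. The left-hand side above is then an upper bound for $\E\log\alpha$.
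\end{proof}

We define a nonlinear cocycle over $\Theta$ by iterating
\[
\Psi_{(x,\eta)}(v)=S_T\big(x+v,\ \eta+G(x,\eta)v\big)-S_T(x,\eta).
\]
It fixes $v=0$, which represents the stationary solution itself. Its linearization there is $J+\cA G$, so its top Lyapunov exponent is at most $\E\log\alpha<0$. Since $G$ is bounded, Lemma~\ref{first} gives a constant $C$ such that $\beta=Ce^{CI}$ satisfies
\begin{align}\label{foa}
\begin{split}
\|\Psi_{(x,\eta)}(v)-(J+\cA G)v\|&\le\beta\|v\|^2,\\
\sup_{t\le T}\|S_t(x+v,\eta+Gv)-S_t(x,\eta)\|&\le\beta\|v\| .
\end{split}
\end{align}
The logarithm of $\beta$ is integrable. This is a first-order approximation condition at the stationary point, in the spirit of \cite{GV26}. The next lemma is the corresponding local stability statement; compare \cite{GV26} and \cite[Theorem~2.10]{GVR23}. In our case it has a short direct proof.

\begin{lemma}[Local stability]\label{stable}
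There are $c>0$ and almost surely positive and finite random variables $r$ and $D$ with the following property. If $\|v_0\|\le r$ and $v_{n+1}=\Psi_{\Theta^n\omega}(v_n)$, then for all $n\geq0$
\[
\|v_n\|\le2De^{-2cn}\|v_0\|\qquad\text{and}\qquad \beta(\Theta^n\omega)\|v_n\|\le2D^2e^{-cn}\|v_0\| .
\]
\end{lemma}

\begin{proof}
Let $c=-\frac13\E\log\alpha$, $\alpha_n=\alpha\circ\Theta^n$ and $\beta_n=\beta\circ\Theta^n$. By Birkhoff's theorem, there is an almost surely finite $D\geq1$ such that
\[
\prod_{j<n}\alpha_j\le De^{-2cn}\qquad\text{and}\qquad \beta_n\le De^{cn}\qquad\text{for all }n.
\]
By \eqref{foa} and $\alpha\ge\varepsilon_0$, we have $\|v_{n+1}\|\le\alpha_n(1+\varepsilon_0^{-1}\beta_n\|v_n\|)\|v_n\|$. Choose $r$ with $2\varepsilon_0^{-1}D^2r\sum_{j\geq0}e^{-cj}\le\log2$. If the claimed bounds hold for all $j<n$, then
\[
\|v_n\|\le De^{-2cn}\|v_0\|\exp\Big(\varepsilon_0^{-1}\sum_{j<n}\beta_j\|v_j\|\Big)\le2De^{-2cn}\|v_0\| .
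\]
The second bound at time $n$ follows, and the induction is complete.
\end{proof}

The feedback is summable along a stable orbit, so it hardly changes the law of the noise. This allows us to return to the original equation.

\begin{proposition}\label{attract}
Under Assumption~\ref{mu}, for $\mu$-almost every $x$ we have $\P_y(\fB_\mu)\to1$ as $y\to x$ in $H_\Lambda$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We show that, for all $x$ and $v$, the image of $\gamma$ under $\eta\mapsto\eta+G(x,\eta)v$ is within $C\|v\|$ of $\gamma$ in total variation. It suffices to consider small $v$.

Decompose $\eta=\xi+\eta^\perp$, where $\xi$ is a standard Gaussian vector in $\cH_0$ and $\eta^\perp$ is independent of $\xi$. For fixed $\eta^\perp$, the map has the form $\xi\mapsto\xi+g(\xi)$, where the supremum and the Lipschitz constant of $g$ are at most $C\|v\|$. It is therefore a bi-Lipschitz bijection. If $\phi$ is the Gaussian density on $\cH_0$, a change of variables bounds the distance by
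\[
\int_{\cH_0}\big|\phi(\xi)-\phi(\xi+g(\xi))\det(1+Dg(\xi))\big|\,\dd\xi\le C\|v\| .
\]

\textbf{Step 2.} For $\mu$-almost every $x$, the event $\fB_\mu$ and the conclusion of Lemma~\ref{stable} hold for almost every noise. Fix such an $x$, and let $\varepsilon>0$. Let $w$ be the solution started at $x$ and driven by the increments $(\eta^n)_{n\geq0}$. Let $v_n$ be the orbit of $v_0=y-x$ under the feedback cocycle, and define
\[
\sigma=\inf\{n:\|v_n\|>\varepsilon e^{-cn}\},\qquad \tilde\eta^n=\eta^n+\mathbf 1_{\{n<\sigma\}}\,G(w_{nT},\eta^n)v_n .
\]
The variables $w_{nT}$, $v_n$ and $\mathbf 1_{\{n<\sigma\}}$ depend only on $\eta^0,\dots,\eta^{n-1}$. By Step~1, the conditional law of $\tilde\eta^n$ given these increments is within $C\varepsilon e^{-cn}$ of $\gamma$. Summing over $n$, we see that the law of $(\tilde\eta^n)_{n\ge0}$ is within $C'\varepsilon$ of $\gamma^{\otimes\mathbb N}$.

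Let $\tilde w$ be the solution started at $y$ and driven by $(\tilde\eta^n)$. By Lemma~\ref{stable}, the probability of the event $\{\|v_0\|\le r,\ \sigma=\infty\}$ tends to one as $y\to x$. On this event $\tilde w_{nT}=w_{nT}+v_n$ for all $n$. By \eqref{foa} and Lemma~\ref{stable}, it follows that $\|\tilde w_t-w_t\|\to0$. So the time averages of $\tilde w$ also converge to $\mu$.

We conclude that $\liminf_{y\to x}\P_y(\fB_\mu)\ge1-C'\varepsilon$. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\section{Main results}\label{res}

Section~\ref{det} shows that two ergodic measures in the same class have a common open set in their supports. Section~\ref{prob} shows that each of them attracts a neighbourhood of its typical points. We now combine these facts. The lattice is no longer fixed.

\subsection{Classification}

\begin{theorem}[Ergodic measures]\label{main}
Let $\nu>0$, and let $\cZ\subset\Z^2\setminus\{0\}$ be finite, symmetric and not contained in a line.
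\begin{enumerate}
\item For every lattice $\Lambda$, equation \eqref{NS} has at most one ergodic invariant measure $\mu_\Lambda$ with $\mu_\Lambda(\cO_\Lambda)=1$.
\item There are no other ergodic invariant measures, except for $\mu_{\mathrm G}$ in Case~II.
\end{enumerate}
In particular, if $\Z^2/\Lambda_0$ has $n$ subgroups, then there are at most $n$ ergodic invariant measures in Case~I and at most $n+1$ in Case~II. Every invariant measure is a convex combination of them.
\end{theorem}

\begin{proof}
The second item is \eqref{classes}. For the first, let $\mu$ and $\mu'$ be ergodic measures carried by $\cO_\Lambda$. Their supports are control invariant and meet $\cO_\Lambda$. By Theorem~\ref{control}, both supports contain a non-empty open set $U\subseteq H_\Lambda$ of full vectors.

In particular $\mu(U)>0$, so Proposition~\ref{attract} applies to $\mu$. It yields a point of $U$ and an open neighbourhood $O\subseteq U$ of that point such that
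\begin{align}\label{O}
\P_y(\fB_\mu)>\tfrac12\qquad\text{for all }y\in O .
\end{align}
Since $O\subseteq\supp\mu'$, we have $\mu'(O)>0$. By Birkhoff's theorem, some $y\in O$ satisfies $\P_y(\fB_{\mu'})=1$. Hence $\fB_\mu\cap\fB_{\mu'}\ne\emptyset$, which forces $\mu=\mu'$. The last assertion follows from the ergodic decomposition.
\end{proof}

\begin{remark}\label{examples}
In Case~II, $\mu_\Lambda$ can exist only if $\Lambda$ contains a non-zero vector shorter than $K$. This is the classical energy--enstrophy argument of \cite{Mar86}. The form $q(w)=\sum_\ell\rho(\ell)|\hat w(\ell)|^2$ is conserved by the nonlinearity and is not affected by the noise. If there is no shorter vector, then $q\geq0$ and $\frac{\dd}{\dd t}q\le-2\nu K^2q$ on $H_\Lambda$. Every invariant measure on $H_\Lambda$ is then carried by $H_{\mathrm{sh}}$.

We obtain the following bounds, valid for every $\nu>0$.
\begin{itemize}
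\item For $\cZ=\{\pm(2,0),\pm(2,2)\}$, an example considered in \cite{HM06}, there are at most five ergodic measures.
\item For $\cZ=\{\pm(2,0),\pm(0,1)\}$ there are at most two.
\item For $\cZ=\{\pm(1,1),\pm(1,-1)\}$, and for $\cZ=\{k:|k|^2=5\}$, there is at most one besides the Gaussian measure.
\end{itemize}
\end{remark}

\begin{corollary}\label{homog}
If the law of $W$ is invariant under spatial translations, then so is every invariant measure of \eqref{NS}.
\end{corollary}

\begin{proof}
A translation maps ergodic invariant measures to ergodic invariant measures. It preserves $H_{\mathrm{sh}}$ and each class $\cO_\Lambda$. By Theorem~\ref{main}, it fixes every ergodic measure.
\end{proof}

\subsection{Time averages}
Our last result identifies the measure that is observed from a given initial state.

\begin{theorem}\label{select}
Consider the setting of Theorem~\ref{main}, and let $\Lambda$ be a lattice.
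\begin{enumerate}
\item For every $x\in H_\Lambda$, almost surely one of the following holds. Either $\mu_\Lambda$ exists and $\frac1t\int_0^t\delta_{w_s}\dd s\to\mu_\Lambda$, or every limit point of these averages is a convex combination of measures $\mu_{\Lambda'}$ with $\Lambda'\subsetneq\Lambda$ and, in Case~II, $\mu_{\mathrm G}$.
\item In Case~I, suppose that $\mu_\Lambda$ exists. Then its support is $H_\Lambda$, and $\P_x(\fB_{\mu_\Lambda})>0$ for every $x\in\cO_\Lambda$. This probability equals one on a residual subset of $H_\Lambda$.
\end{enumerate}
In particular, the time averages converge almost surely from every initial condition in Case~I if $\Lambda_0$ has prime index, and in Case~II if $\Lambda_0=\Z^2$.
\end{theorem}

\begin{proof}
(1) The time averages are almost surely tight, by the bound on $\frac1t\int_0^t\|\nabla w_s\|^2\dd s$. For bounded continuous $f$ and $\tau>0$, the strong law for martingales shows that the time average of $f(w_{s+\tau})-P_\tau f(w_s)$ tends to zero almost surely. Use a countable determining family of functions $f$, rational $\tau$, and the Feller property. It follows that almost surely every limit point is invariant. By Theorem~\ref{main}, it is a convex combination of the ergodic measures carried by $H_\Lambda$.

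Suppose that some limit point gives positive weight to $\mu_\Lambda$. It then charges the open set $O$ of \eqref{O}, taken for $\mu=\mu_\Lambda$. So $w_t\in O$ at arbitrarily large rational times. By the Markov property and L\'evy's zero--one law, $\P_{w_t}(\fB_{\mu_\Lambda})$ converges almost surely along rational times to the indicator of $\fB_{\mu_\Lambda}$. By \eqref{O}, this indicator equals one.

(2) The statement about the support is Theorem~\ref{control}(1). By the same theorem, $O$ can be reached from every $x\in\cO_\Lambda$ by some control. Hence it is reached with positive probability, and \eqref{O} gives $\P_x(\fB_{\mu_\Lambda})>0$.

By Proposition~\ref{attract}, for each $j\geq1$ the interior of $\{y:\P_y(\fB_{\mu_\Lambda})>1-1/j\}$ has full $\mu_\Lambda$-measure. It is therefore dense in $H_\Lambda$. The intersection of these open sets is the required residual set.

In the two final examples, apply (1) with $\Lambda=\Z^2$. The second alternative then leaves only one possible limit point.
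\end{proof}

\begin{remark}\label{collinear}
If $\cZ$ is collinear, the noise is fixed by a continuous group of translations. It may also be fixed by a glide reflection, such as $w(x_1,x_2)\mapsto-w(-x_1,x_2+\pi)$ for $\cZ=\{\pm(0,1)\}$. There are then infinitely many symmetry classes, and lattices do not list all of them. Our proof uses two independent forced directions in Lemma~\ref{graph} and in Step~2 of the appendix.
\end{remark}

\appendix
\section{Proof of Proposition~\ref{algebra}}\label{app}

Note that $\fb_\C$ is closed under conjugation. By (A2), it contains $[L_k,Z]$ whenever $k\in\cK$ and $Z\in\fb_\C$ has weights of order $O(|\ell|^{-1})$. In particular, this holds for finite matrices $Z$.

\medskip
\noindent\textbf{Step 1. Diagonal operators.}
By (A1), $D_k=[L_k,L_{-k}]$ belongs to $\fb_\C$ for $k\in\cK$. By \eqref{ck}, $D_ke_\ell=h_k(\ell)e_\ell$, where $h_k(\ell)=0$ if $k\times\ell=0$, and otherwise
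\begin{align}\label{hk}
h_k(\ell)=(k\times\ell)^2\rho_k(\ell)\big(\rho_k(\ell+k)-\rho_k(\ell-k)\big)=\frac{4(k\times\ell)^2(k\cdot\ell)\,\rho_k(\ell)}{|\ell+k|^2|\ell-k|^2}.
\end{align}
The function $h_k$ is odd. As $|\ell|\to\infty$,
\begin{align}\label{gk}
h_k(\ell)=g_k(\ell)\big(1+O(|\ell|^{-2})\big),\qquad g_k(\ell)=\frac{4(k\times\ell)^2(k\cdot\ell)}{|k|^2|\ell|^4},
\end{align}
and $g_k$ is homogeneous of degree $-1$. Fix $a$ with $k\times a\ne0$, and put $\tau(a)=|k\times a|/|k|^2$ and $\theta(a)=k\cdot a/|k|^2$. Then, as $s\to\infty$,
\begin{align}\label{line}
h_k(a+sk)=4\tau(a)^2s^{-3}-12\,\tau(a)^2\theta(a)s^{-4}+O(s^{-5}).
\end{align}

We shall use the following \emph{selection principle}. Let $Z\in\fb_\C$ be a shift with step $p$ and weight $z$. Suppose that finitely many diagonal operators in $\fb_\C$ have real eigenvalues that tend to zero at infinity, and collect these eigenvalues in a vector $d(\ell)$. Put $\delta(\ell)=d(\ell+p)-d(\ell)$. Then, for every $\delta_*\ne0$, the shift with weight $z\,\mathbf 1_{\{\delta=\delta_*\}}$ is a finite matrix and belongs to $\fb_\C$.

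To see this, note that commutators with the diagonal operators multiply $z$ by the components of $\delta$. So $\fb_\C$ contains the shift with weight $P(\delta)z$ for every polynomial $P$. Since $\delta(\ell)\to0$, the indicator of $\{\delta_*\}$ is continuous on the compact closure of the range of $\delta$. It is thus a uniform limit of polynomials there, and (A3) applies.

\medskip
\noindent\textbf{Step 2. One phase rotation in each sector.}
Fix a sector $\kappa$ and non-parallel $k,k'\in\cZ$. Choose a line $\ell_0+\Z k\subset\kappa$ whose distance from the origin exceeds the length of every element of $\cZ$. On this line $c_k$ and $\rho_k$ do not vanish, and consecutive points are neighbours.

By \eqref{line}, far out in the direction $k$ we have $h_k(\ell)>0$ and $h_k(\ell+k)\neq h_k(\ell)$. Let $\ell_1$ be a point of the line from which both properties hold onwards. Apply the selection principle to $[D_k,L_k]\in\fb_\C$, with $d=h_k$ and $\delta_*=\delta(\ell_1)$. We obtain a finite matrix $X\in\fb_\C$, which is a shift with step $k$ and has non-zero weight at $\ell_1$. Let $a$ be the last point of the line, in the direction $k$, at which its weight is non-zero. Then $h_k(a)>0$.

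For $n\ge1$, the operator
\[
X_n=\ad(L_k)^nX=\sum_{j=0}^n(-1)^j\binom njL_k^{n-j}XL_k^j\in\fb_\C
\]
is a shift with step $p_n=(n+1)k$. By the choice of $a$, only the term $j=0$ acts non-trivially on $e_a$. Hence the weight of $X_n$ at $a$ is not zero.

Let $h=(h_k,h_{k'})$. We claim that, for all large $n$, the equation
\begin{align}\label{res-eq}
h(\ell+p_n)-h(\ell)=h(a+p_n)-h(a)
\end{align}
has only the solutions $\ell=a$ and $\ell=-a-p_n$.

Suppose that there is another solution for infinitely many $n$. The right-hand side tends to $-h(a)\ne0$, and $h$ vanishes at infinity. So, along a subsequence, $\ell$ or $\ell+p_n$ stays bounded. Since $h$ is odd, \eqref{res-eq} is unchanged by $\ell\mapsto-\ell-p_n$. We may therefore assume that the other solution is a fixed point $a'\ne a$. Letting $n\to\infty$ gives $h(a')=h(a)$, and in particular $k\times a'\neq0$. It follows that $h(a'+p_n)=h(a+p_n)$ for infinitely many $n$.

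By \eqref{line}, the first component of this identity gives $\tau(a')=\tau(a)$ and $\theta(a')=\theta(a)$. Thus $a'-a$ is a non-zero vector orthogonal to $k$. For the second component, \eqref{gk} gives
\[
h_{k'}(a'+sk)-h_{k'}(a+sk)=s^{-2}(a'-a)\cdot\nabla g_{k'}(k)+O(s^{-3}).
\]
If $\vartheta$ is the angle from $k'$ to $\ell$, then $g_{k'}(\ell)=4|k'||\ell|^{-1}\sin^2\vartheta\cos\vartheta$. The angular derivative of this function is a non-zero multiple of $\sin\vartheta\,(2\cos^2\vartheta-\sin^2\vartheta)$. It does not vanish at $\ell=k$, because $k\times k'$ is a non-zero integer and $2(k\cdot k')^2=(k\times k')^2$ would make $\sqrt2$ rational. So the coefficient of $s^{-2}$ is not zero. This contradiction proves the claim.

Put $b=a+p_n$, with $n$ large. The selection principle, applied to $X_n$ with $d=h$, now yields
\[
Y=\alpha E_{b,a}+\beta E_{-a,-b}\in\fb_\C,\qquad \alpha,\beta\in\R,\quad\alpha\ne0 .
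\]
We check that $\beta\ne0$. A shift with step $p$ and weight $z$ is skew for the bilinear form $\sum_\ell\rho_k(\ell)\hat v(\ell)\hat v'(-\ell)$ if and only if
\[
\rho_k(\ell+p)z(\ell)+\rho_k(\ell)z(-\ell-p)=0 .
\]
This holds for $L_{\pm k}$. It is preserved by commutators. It is also preserved by our selections, since they are symmetric under $\ell\mapsto-\ell-p$. Hence $\beta=-\alpha\rho_k(b)/\rho_k(a)\neq0$.

As $a$ and $b$ are not parallel, a direct computation gives
\begin{align}\label{RbRa}
[Y,\bar Y]=\alpha\beta\,(R_b-R_a).
\end{align}
When $n\to\infty$, $R_b$ tends to zero strongly on every $H^s$. By (A3), $R_a\in\fb_\C$.

\medskip
\noindent\textbf{Step 3. Propagation.}
Let $a$ now be any frequency with $R_a\in\fb_\C$. Let $k\in\cK$ satisfy $k\times a\ne0$, and put $b=a+k$. Apply the selection principle to $[R_a,L_k]$, with the diagonal operator $R_a$ and $\delta_*=-1$. Only the weights at $a$ and $-b$ remain. By \eqref{ck},
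\begin{align}\label{edge}
Y_{b,a}:=\rho_{b-a}(a)E_{b,a}-\rho_{b-a}(b)E_{-a,-b}\in\fb_\C,\qquad Y_{a,b}=-\bar Y_{b,a}\in\fb_\C .
\end{align}
If $a$ and $b$ are neighbours, both coefficients are non-zero, and \eqref{RbRa} gives $R_b\in\fb_\C$.

The point found in Step~2 is joined to far points along its line. By Lemma~\ref{graph}, $R_a\in\fb_\C$ for every active $a$ of large norm, and in Case~II for every active $a$.

\medskip
\noindent\textbf{Step 4. Case II.}
For neighbours $a,b$ we have $Z_{b,a}=Y_{b,a}\in\fb_\C$, and $Z_{a,a}=\rho(a)R_a\in\fb_\C$. If $a\ne b$ and $m\notin\{\pm a,\pm b\}$, then
\begin{align}\label{chain}
[Z_{b,m},Z_{m,a}]=\rho(m)Z_{b,a}.
\end{align}
Let $a\ne b$ lie in a common sector. Choose a chain joining them and a disc centred at the origin that contains it. Extend the chain until it first leaves the disc, at a point $m$. No other point of the extended chain equals $\pm m$, and neighbours are never parallel. Induction along the chain, starting from $m$ and using \eqref{chain}, gives $Z_{c,m}\in\fb_\C$ for every other point $c$ of the chain. Also $Z_{m,c}=-\bar Z_{c,m}\in\fb_\C$. One more application of \eqref{chain} gives $Z_{b,a}\in\fb_\C$.

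Now let $m$ be passive. Choose $k\in\cZ$ not parallel to $m$ with $k\cdot m\le0$, and put $a=m-k$. Then $|a|>K$, so $a$ is active. Since $\rho(m)=0$, \eqref{edge} gives $E_{m,a}\in\fb_\C$. For $a'\ne\pm a$ in the sector of $a$, we have
\[
[E_{m,a},Z_{a,a'}]=\rho(a')E_{m,a'} .
\]
Applying this identity at most twice reaches every point of the sector. This proves the second item of the proposition.

\medskip
\noindent\textbf{Step 5. Case I.}
Let $a$ and $b$ be non-parallel points of a sector. Choose $n\in\Lambda_0\setminus\{0\}$ orthogonal to $a$, and put $m=a+tn$, where $t$ is a large integer. Then $R_m\in\fb_\C$, and $m$ is parallel to neither $a$ nor $b$. Since $\cK=\Lambda_0\setminus\{0\}$, \eqref{edge} shows that $\fb_\C$ contains
\[
[Y_{b,m},Y_{m,a}]=\rho_{b-m}(m)\rho_{m-a}(a)\,E_{b,a}-\rho_{m-a}(m)\rho_{b-m}(b)\,E_{-a,-b}.
\]
As $t\to\infty$,
\[
t^3\rho_{b-m}(m)\to\frac{2\,n\cdot b}{|n|^4}\ne0,\qquad \rho_{m-a}(a)\to-\frac1{|a|^2},\qquad \rho_{m-a}(m)=O(t^{-4}),
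\]
and $\rho_{b-m}(b)$ stays bounded. Multiplying by $t^3$ and using (A3), we obtain $E_{b,a}\in\fb_\C$.

If $a$ and $b$ are parallel, choose $m$ in their sector and not parallel to them. The commutator $[E_{b,m},E_{m,a}]$ equals $E_{b,a}$ if $a\ne b$, and $E_{a,a}-E_{m,m}$ if $a=b$. In the latter case we let $|m|\to\infty$ and use (A3). This proves the first item. \qed

\end{document}
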